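\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathbb U}
\newcommand{\bH}{\mathbf H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
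\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\wt}{\widetilde}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\br}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\gr}{gr}

\title{Phases of Abelian Gauged Linear Sigma Models in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two phases of a compact Calabi--Yau gauged linear sigma model with abelian gauge group have equivalent quasimap theories in all genera. The generating series converge, those of one phase continue analytically to any other phase, and the results differ by Givental's action of a gauge equivalence between the two quantum $D$-modules. The gauge group may have any rank, and all broad and twisted sectors are included. In particular we obtain a higher genus LG/CY correspondence for complete intersections in weighted projective spaces and in toric stacks.
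\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The LG/CY correspondence compares two GIT quotients of one vector space carrying one potential. In \cite{Sh}, following \cite{ChR, CIR, LPS}, Shoemaker proves it in genus zero for Fermat hypersurfaces and their finite quotients, under a convexity assumption. It takes the form of a gauge equivalence
\[\Theta = L'\circ \UU\circ L^{-1}\]
between two quantum $D$-modules, where $L$ and $L'$ are the fundamental solutions and $\UU$ is a constant symplectic map. He points out that the natural setting for such statements is the \emph{gauged linear sigma model} (GLSM) of Witten \cite{Wi} and Fan--Jarvis--Ruan \cite{FJR}. There one expects much more: all GIT quotients, or \emph{phases}, of a Calabi--Yau GLSM should be limits of a single theory, in every genus. In a diagram, for any two phases $\theta$ and $\theta'$ there should be a square
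\begin{equation}\label{e:square}
\begin{tikzcd}[column sep=large]
\Omega^\theta \ar[r, "\Theta"] \ar[d, "\text{genus zero}"'] & \Omega^{\theta'} \ar[d, "\text{genus zero}"]\\
QDM(\theta) \ar[r, "\Theta"] & QDM(\theta').
\end{tikzcd}
\end{equation}
Here $\Omega^\theta$ is the theory of the phase $\theta$ in all genera, a collection of classes on the moduli spaces $\Mbar_{g,n}$. The top arrow is Givental's action, a finite sum over stable graphs.

In this paper we construct \eqref{e:square} for all abelian gauge groups. A GLSM consists of a vector space $V$, a group $\Gamma$ with a character $\chi$ whose kernel is the gauge group $G$, and a potential $w$. We call it \emph{compact} if $\op{Crit}(w)\sslash G$ is finite. The classes $\Omega^\theta_{g,n}(s)$ and the fundamental solution $L^\theta(s,z)$ are series in a K\"ahler parameter $s\in\hG_\CC=\op{Hom}(\Gamma,\CC^*)\otimes\CC$. They are defined on the full state space $\cH_\theta$.

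\begin{theorem}[Proposition~\ref{p:conv} and Theorem~\ref{t:main}]\label{t:intro}
Consider a compact Calabi--Yau abelian GLSM.
\begin{enumerate}
\item For each phase $\theta$, the series $L^\theta$ and $\Omega^\theta_{g,n}$ converge on a nonempty convex open set $\mathcal U_\theta\subset\hG_\CC$ which is independent of $g$ and $n$.
\item Let $\gamma$ be a path from $\mathcal U_\theta$ to $\mathcal U_{\theta'}$. After an arbitrarily small perturbation of $\gamma$, all these series continue analytically along $\gamma$. There is a degree-preserving symplectic isomorphism $\UU\colon\cH_\theta[z^{\pm1}]\to\cH_{\theta'}[z^{\pm1}]$ such that $\Theta=L^{\theta'}\circ\UU\circ(L^\theta)^{-1}$ is polynomial in $z$ and, in all genera,
\[\Omega^{\theta'}(s)=\Theta(s,z)\cdot\Omega^\theta(s).\]
\end{enumerate}
\end{theorem}

The theorem applies in the following situations (Example~\ref{ex:models}).
\begin{itemize}
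\item It relates a quasi-smooth Calabi--Yau complete intersection in weighted projective space, or its quotient by a diagonal group, to its Landau--Ginzburg phase. The degrees need not be equal, and there is no Fermat, Gorenstein or convexity assumption.
\item It relates all phases attached to a general Calabi--Yau complete intersection of base point free divisors in a toric stack, whether they are geometric, hybrid or affine.
\item For $\theta=\theta'$ it says that monodromy in the K\"ahler parameter acts on the higher genus theory through Givental's action.
\end{itemize}

We state the limits of the result. We work with quasimap stability $\epsilon=0+$, which is the stability condition of \cite{FJR} that exists in every phase. Our classes extend the cosection localized classes of \cite{FJR} to all sectors (Remark~\ref{r:compare}), but we do not compare this extension with those of \cite{KL2, FK}. We do not treat non-abelian gauge groups, and we do not prove that $\UU$ is induced by an equivalence of categories.

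\subsection{One model containing all phases}

We add fields $y_0,\dots,y_m$ and one more $\CC^*$ to obtain a \emph{master model}. It is Fano, so its invariants are polynomial in the Novikov variables. It carries a $\CC^*$-action whose fixed loci include prescribed phases $\theta_0,\dots,\theta_m$. If $(t,Q)$ are the parameters of the master model, these phases correspond to the $m+1$ roots $\kappa$ of
\[\kappa(\kappa+1)\cdots(\kappa+m)=Q.\]
The summand of the master theory attached to a root has as its leading term the theory of the corresponding phase, evaluated essentially at $s=t+\sum_b\theta_b\log(\kappa+b)$. Monodromy permutes the roots transitively, and this carries each phase to every other. A shift operator shows that the continuation respects leading terms. No mirror theorem and no semisimplicity are used.

\subsection{Connections to other work}

Besides the papers cited above, genus zero comparisons of phases were proven for one-parameter complete intersections in \cite{ClRo}, and for central charges of abelian GLSMs in \cite{AL}. In all genera, semisimple cases were treated in \cite{IMRS, CI}. Very recently, Guo--Janda--Ruan \cite{GJR} proved a polynomial form of the all-genus LG/CY correspondence for the quintic. Chang--Chao--Fan \cite{CCF} obtained the form conjectured in \cite{ChR} for the Fermat quintic, and state it for weighted Fermat hypersurfaces and their diagonal quotients.

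The paper \cite{CCF} is the closest to this one. It uses the mixed-spin-P master space of \cite{CLLL, CGL}. The ideas of exchanging two phases by permuting the roots of an equation, and of then passing to leading terms, both appear there, and they are carried out with explicit hypergeometric periods. What is new here is a Fano master model for an arbitrary abelian GLSM, its localization formula in all sectors, and a continuation argument which needs no formula for the periods.

Our treatment of broad sectors combines cosection localization \cite{KL1} with dimensional reduction. It is close in spirit to \cite{KL2, FK} and to the Lagrangian classes announced by Khan, Kinjo, Park and Safronov. Theorem~\ref{t:loc} follows the method of \cite{Gi, CGT}, and shift operators are taken from \cite{BMO}.

\section{Setup}\label{s:setup}

All homology has complex coefficients, and Koszul signs are suppressed.

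\begin{definition}
An \emph{abelian GLSM} $(V,\Gamma,\chi,w)$ consists of $V=\CC^N$, a closed subgroup $\Gamma\leq(\CC^*)^N$, a surjective character $\chi\colon\Gamma\to\CC^*$, and a polynomial $w$ on $V$ with $w(\gamma x)=\chi(\gamma)w(x)$. The \emph{gauge group} is $G=\ker\chi$.
\end{definition}

Let $\hG$ and $\widehat G$ be the character groups, written additively, and let $\rho_1,\dots,\rho_N\in\hG$ be the weights of $V$. A \emph{phase} is a character $\theta\in\hG$ whose image in $\widehat G_\QQ$ lies in no proper subspace spanned by weights. A point $x$ is $\theta$-semistable if this image lies in the cone spanned by $\{\rho_i: x_i\neq0\}$. Such points have finite stabilizers in $G$, so
\[Y_\theta:=[V^{ss}(\theta)/G]\]
is a smooth Deligne--Mumford stack, proper over the affine quotient $V\sslash G$. It depends only on the chamber of $\theta$. For $\xi\in\hG_\CC$ we also write $\xi$ for the corresponding class in $H^2(Y_\theta)$. The class $\chi$ is zero.

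\begin{definition}
The GLSM is \emph{compact} if the affine quotient $\op{Crit}(w)\sslash G$ is finite. It is \emph{Calabi--Yau} if $\sum\rho_i=q\chi$ in $\hG_\QQ$ for some $q\in\QQ$. In that case we put $\hat c:=N-\dim G-2q$.
\end{definition}

All GLSMs below are compact. The critical locus of $w$ on each $Y_\theta$ is then proper.

\begin{example}\label{ex:models}
(1) Let $f_1,\dots,f_r$ define a quasi-smooth complete intersection of degrees $d_j$ in $\PP(c_1,\dots,c_n)$. Let $\CC^*$ act on $x_i$ and $p_j$ with weights $c_i$ and $-d_j$, and let $w=\sum p_jf_j(x)$. Let $G$ be generated by this $\CC^*$ and a finite diagonal group preserving $w$, and let $\Gamma$ be generated by $G$ and the scaling of $p$. At a critical point $x=0$ or $p=0$, so the model is compact. It is Calabi--Yau if $\sum c_i=\sum d_j$. The two phases are the complete intersection and its Landau--Ginzburg dual.

(2) Suppose that $w$ is a general combination of monomials whose only common zero on $V\sslash G$ is the origin. Critical points lie on $w=0$ by homogeneity, so the model is compact by Bertini's theorem. This applies to $w=\sum p_jf_j$, where the $f_j$ are general sections of base point free line bundles $L_j$ on a projective toric stack. Indeed one phase is the total space of $\bigoplus L_j^{-1}$. It surjects onto $V\sslash G$, and on it the monomials of $w$ vanish simultaneously only along the zero section.
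\end{example}

\section{Enumerative invariants}\label{s:inv}

Fix a phase $\theta$, write $Y=Y_\theta$, and let $IY$ be the inertia stack. For a stack $X$ with a regular function $W$, put
\[\bH(X,W):=H^{BM}_*(\{\re W\leq0\}).\]
If $X$ is smooth this is $H^*(X,\{\re W>0\})$. In the appendix we define \emph{cosected morphisms} $f\colon\cM\to(B,W)$. Such a morphism has a degeneracy locus $Z\subset\cM$ and a pullback $f^!\colon\bH(B,W)\to H^{BM}_*(Z)$.

\subsection{State space}

Choose a cocharacter of $\Gamma$ on which $\chi$ is positive. It gives an action of $\RR_{>0}$ on $IY$ which rescales $w$. Thus $\bH(IY,w)$ is the relative cohomology used in \cite{FJR}.

\begin{lemma}\label{l:kunneth}
Suppose that $X_1$ and $X_2$ carry actions of $\RR_{>0}$ which rescale $W_1$ and $W_2$ nontrivially. Then the exterior product is an isomorphism
\[\bH(X_1,W_1)\otimes\bH(X_2,W_2)\cong\bH(X_1\times X_2,W_1+W_2).\]
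\end{lemma}

\begin{proof}
The complement of $\{\re W_1\leq0\}\times\{\re W_2\leq0\}$ in $\{\re(W_1+W_2)\leq0\}$ is the disjoint union of $\{0<\re W_1\leq-\re W_2\}$ and the symmetric set. By rescaling, each is a product with the interval $(0,1]$, and so has no Borel--Moore homology.
\end{proof}

Choose $\zeta\in\Gamma$ with $\chi(\zeta)=-1$. The involution $(x,g)\mapsto(\zeta x,g^{-1})$ of $IY$ changes the sign of $w$. Let $\varepsilon\colon IY\to IY\times IY$ be its graph. By Lemma~\ref{l:kunneth} we obtain a class
\[\eta:=\varepsilon_*[IY]=\sum e_i\otimes e^i\in\bH(IY,w)^{\otimes2}.\]
The normal bundle of $\varepsilon$ and the normal derivative of $w\boxplus w$ make $\varepsilon$ a cosected morphism. Its degeneracy locus is the critical locus of $w$, which is proper. Define a supersymmetric pairing by
\[(\alpha,\beta):=\int\varepsilon^!(\alpha\times\beta).\]

\begin{definition}
The \emph{state space} $\cH_\theta$ is the quotient of $\bH(IY,w)$ by the radical of this pairing. In the Calabi--Yau case, a class of cohomological degree $k$ on the sector $g$ has degree $|\alpha|:=k/2+\op{age}(g)-q$.
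\end{definition}

Then $\eta$ has degree $\hat c$. We will see that all invariants vanish on the radical, so nothing is lost by dividing by it.

\subsection{Quasimaps}

Assume $2g-2+n>0$ or $(g,n)=(0,2)$. Let $\fB_{g,n}$ be the smooth Artin stack of the following data:
\begin{itemize}
\item an $n$-marked twisted curve $C$ of genus $g$ with $\omega_{\log}$ nef, and sections of the marking gerbes;
\item a representable principal $\Gamma$-bundle $P$, with an isomorphism $L_\chi\cong\omega_{\log}$.
\end{itemize}
Here $L_\xi$ is the line bundle associated to $\xi\in\hG$. Put $\cV=\bigoplus L_{\rho_i}$, and let $\Sigma$ be the union of the markings. The \emph{degree} $d\in\op{Hom}(\hG,\QQ)$ is given by $\xi\cdot d=\deg L_\xi$. In particular $\chi\cdot d=2g-2+n$. A \emph{bridge} is a rational component with exactly two special points.

\begin{definition}
A \emph{stable quasimap} is a point of $\fB_{g,n}$ with a section $u\in H^0(C,\cV)$, such that $u$ is $\theta$-semistable at all generic points, nodes and markings, and $L_\theta$ has positive degree on every bridge. We write $\cQ_{g,n,d}$ for the stack of stable quasimaps of degree $d$.
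\end{definition}

\begin{theorem}[{\cite[Theorem~1.1.1 and Section~5]{FJR}}, for $\epsilon=0+$]\label{t:FJR}
The stack $\cQ_{g,n,d}$ is a separated Deligne--Mumford stack of finite type. If the critical locus of $w$ on $Y$ is proper, then the closed substack on which $dw(u)=0$ is proper.
\end{theorem}

\begin{lemma}\label{l:deg}
There are positive constants $M,c_1,c_2$, independent of $g$ and $n$, such that if $\cQ_{g,n,d}$ is nonempty then $Md$ is integral and
\[\|d\|\leq c_1\,\theta\cdot d+c_2(2g-2+n).\]
\end{lemma}

\begin{proof}
Take for $M$ a multiple of the orders of all stabilizers in $Y$. On a component $C'$ of degree $d'$ we can write $\theta=\sum_{i\in I}a_i\rho_i+b\chi$, where $a_i>0$, $u_i|_{C'}\neq0$, and the $\rho_i$ with $i\in I$ together with $\chi$ form a basis of $\hG_\QQ$. These basis elements have nonnegative degree on $C'$. Hence $\|d'\|\leq c_1\theta\cdot d'+c_2\chi\cdot d'$. Now sum over the components.
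\end{proof}

The proof also shows that the condition on a bridge is equivalent to $d'\neq0$. So $\cQ_{g,n,d}$ depends only on the chamber of $\theta$.

\subsection{Virtual classes}

Let $B$ be the stack of points of $\fB_{g,n}$ together with a semistable section of $\cV|_\Sigma$. The residue trivializes $\omega_{\log}|_\Sigma$, so there is a smooth map $B\to(IY)^n$. Let $W$ be the sum of the $n$ pullbacks of $w$. The evaluation map $f\colon\cQ_{g,n,d}\to B$ has the usual perfect obstruction theory of a space of sections, with
\[\fE=h^1/h^0\big(R\pi_*\cV(-\Sigma)\big).\]
Let $\sigma$ be the linear function on $\fE$ given by
\[H^1(C,\cV(-\Sigma))\xrightarrow{dw(u)}H^1(C,\omega_{\log}(-\Sigma))=H^1(C,\omega_C)=\CC.\]

\begin{lemma}
These data make $f$ a cosected morphism with proper degeneracy locus.
\end{lemma}

\begin{proof}
The function $f^*W$ is the sum of the residues of $w(u)\in H^0(\omega_{\log})$, so it is zero. Consider a family of quasimaps over an affine scheme, a square-zero extension with ideal $J$, and an extension of the map to $B$. Choose local extensions $u_\alpha$ of $u$ with the prescribed values on $\Sigma$. The obstruction class is the cocycle $u_\alpha-u_\beta$, and
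\[dw(u)(u_\alpha-u_\beta)=w(u_\alpha)-w(u_\beta).\]
The trace of this cocycle is the sum of the residues of the local forms $w(u_\alpha)$, which is $W\in J$. (This fixes our sign convention for the trace.) Now embed $\cQ_{g,n,d}$ locally in a scheme smooth over $B$, and apply this to the first infinitesimal neighborhood. We find that $\sigma$ restricts on the normal cone to the normal derivative of $W$.

By Serre duality $\sigma$ vanishes exactly where $dw(u)=0$. This locus is proper by Theorem~\ref{t:FJR}.
\end{proof}

For $\alpha_i\in\bH(IY,w)$ on sectors of order $r_i$, put
\[[\cQ_{g,n,d}](\alpha_1,\dots,\alpha_n):=r_1\cdots r_n\,f^!(\alpha_1\times\dots\times\alpha_n).\]
The factors $r_i$ compensate for the sections of the gerbes, as in \cite[Section~6]{AGV}. Cotangent classes $\psi_i$ and boundary divisors always refer to the coarse curve.

\begin{proposition}\label{p:glue}
\begin{enumerate}
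\item Let $D$ be the divisor in $\fB_{g,n}$ of curves with a node, with a given distribution of genus, markings and degree. Then $D\cap[\cQ_{g,n,d}](\alpha)$ is obtained from the virtual class for the normalized curves by inserting $\eta$ at the two new markings. As usual, one divides by two if the branches are interchangeable.
\item The class $[\cQ_{g,n,d}](\dots,\alpha)$ is unchanged if $\alpha$ is replaced by $\sum e_i(e^i,\alpha)$. The same holds for the pairing.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\cM\to B$ be the cosected morphism for the normalized curves. If these are disconnected, its pullback is a product by Lemma~\ref{l:props}(3). Take the base change along the proper map $\varepsilon$ at the two new markings. By Lemma~\ref{l:props}(1), the resulting class pushes forward to the class with $\eta$ inserted.

On the other hand, the residues on the two branches of a node are opposite, so the base change is the stack of nodal quasimaps. Its obstruction theory is taken relative to the value at the node, and by Lemma~\ref{l:props}(2) we may forget this value. By Lemma~\ref{l:props}(1), applied to the boundary of $\fB_{g,n}$, the class then computes $D\cap[\cQ_{g,n,d}](\alpha)$. The multiplicities at an orbifold node depend only on the stack of twisted curves, and they cancel as in \cite[Section~5]{AGV}.

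(2) Apply the same argument to the product of $f$ and $\varepsilon$. The base change is $\cQ_{g,n,d}\times_{IY}IY=\cQ_{g,n,d}$.
\end{proof}

By (2), the classes descend to $\cH_\theta$, and there $\eta$ is dual to the pairing.

\begin{definition}
For $2g-2+n>0$ let $\op{st}\colon\cQ_{g,n,d}\to\Mbar_{g,n}$ be stabilization. For $t\in\hG_\CC$ define
\begin{align*}
\Omega^\theta_{g,n}(t)(\alpha_1,\dots,\alpha_n)&:=\sum_d e^{t\cdot d}\op{st}_*[\cQ_{g,n,d}](\alpha_1,\dots,\alpha_n),\\
\br{\alpha\psi^a,\beta\psi^b}&:=\sum_{d\neq0}e^{t\cdot d}\int\psi_1^a\psi_2^b\cap[\cQ_{0,2,d}](\alpha,\beta).
\end{align*}
These are formal series, completed as $\theta\cdot d\to\infty$. We regard the first as taking values in $H^*(\Mbar_{g,n})$.
\end{definition}

By Riemann--Roch the virtual dimension of $\cQ_{g,n,d}$, with sectors $g_i$, is
\begin{equation}\label{e:vdim}
(\dim Y-3)(1-g)+n+\Big(\sum\rho_i\Big)\cdot d-\sum\op{age}(g_i).
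\end{equation}
In the Calabi--Yau case, $\Omega^\theta_{g,n}(\alpha_1,\dots,\alpha_n)$ therefore has complex degree
\begin{equation}\label{e:hom}
\hat c(g-1)+\sum|\alpha_i|.
\end{equation}

\begin{remark}\label{r:compare}
Suppose that each $\alpha_i$ is pushed forward from a smooth closed substack of $IY$ on which $w$ vanishes. This holds for narrow classes, and for ambient classes in a geometric phase. By Lemma~\ref{l:props}(1) we may constrain the markings to lie in these substacks. Then $W=0$, and by Remark~\ref{r:KL} we recover the cosection localized class used in \cite{FJR}. The relation of that class to Gromov--Witten, FJRW and hybrid invariants is the subject of \cite{CJW, Zh, CJR}. We will not use these comparisons.
\end{remark}

\section{Structures}\label{s:str}

\subsection{Quantum $D$-modules}

For $\xi\in\hG_\CC$ let $\partial_\xi$ be the derivative with respect to $t$ in the direction $\xi$. Define operators on $\cH_\theta$ by
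\[(S(z)\alpha,\beta)=(\alpha,\beta)+\br{\frac{\alpha}{z-\psi},\beta},\qquad (A_\xi\alpha,\beta)=(\xi\alpha,\beta)+\partial_\xi\br{\alpha,\beta}.\]

\begin{proposition}\label{p:S}
Let $\bar\psi_i$ be the cotangent classes on $\Mbar_{g,n}$. Then
\begin{gather}
z\partial_\xi S=A_\xi S-S\xi,\label{e:ode}\\
\frac{(\alpha,\beta)}{z+z'}+\br{\frac{\alpha}{z-\psi},\frac{\beta}{z'-\psi}}=\frac{(S(z)\alpha,S(z')\beta)}{z+z'},\label{e:unit}\\
\sum_de^{t\cdot d}\op{st}_*[\cQ_{g,n,d}]\Big(\frac{\alpha_1}{z_1-\psi_1},\dots\Big)=\Omega_{g,n}\Big(\frac{S(z_1)\alpha_1}{z_1-\bar\psi_1},\dots\Big).\label{e:anc}
\end{gather}
\end{proposition}

\begin{proof}
The curves in $\fB_{0,2}$ are chains. Let $L$ be a line bundle of degree $e$ on the universal coarse chain, and let $l_1,l_2$ be its Chern classes at the two markings. Let $D_{e_2}$ be the divisor of nodes such that $L$ has degree $e_2$ on the side of the second marking. Then, as in \cite{LP},
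\begin{equation}\label{e:LP}
l_1-l_2+e\psi_1=\sum e_2D_{e_2}.
\end{equation}
To see this, twist $L$ by $-e$ times the first marking, and over each $D_{e_2}$ by $-e_2$ times the side containing the first marking. The result is trivial on fibers, so it has the same class at both markings.

Insert \eqref{e:LP} for a power of $L_\xi$ into $\br{\alpha/(z-\psi),\beta}$ and use Proposition~\ref{p:glue}. This gives \eqref{e:ode}. If $L$ is the bundle of the second marking, \eqref{e:LP} says that $\psi_1+\psi_2$ is the total boundary. Together with
\[\frac{z+z'}{(z-\psi_1)(z'-\psi_2)}=\frac1{z-\psi_1}+\frac1{z'-\psi_2}+\frac{\psi_1+\psi_2}{(z-\psi_1)(z'-\psi_2)}\]
this gives \eqref{e:unit}. Finally, $\psi_i-\bar\psi_i$ is the divisor of nodes which cut off a chain containing the $i$th marking. So \eqref{e:anc} follows from
\[\frac1{z-\psi_i}=\frac1{z-\bar\psi_i}+\frac{\psi_i-\bar\psi_i}{(z-\psi_i)(z-\bar\psi_i)}.\qedhere\]
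\end{proof}

\begin{definition}
The quantum $D$-module $QDM(\theta)$ is the trivial bundle with fiber $\cH_\theta[z]$, with its pairing and the connection $\partial_\xi-z^{-1}A_\xi$. By \eqref{e:ode} it has the fundamental solution
\[L^\theta(t,z):=S^\theta(t,z)\,e^{t/z}.\]
\end{definition}

We write $^*$ for adjoints. By \eqref{e:unit}, $S(-z)^*S(z)=1$.

\subsection{Givental's action}

A \emph{theory} on a vector space $H$ with a nondegenerate pairing is a collection of symmetric maps $\Omega_{g,n}\colon H^{\otimes n}\to H^*(\Mbar_{g,n})$. An invertible series $R(z)\colon H\to H'$ is \emph{symplectic} if $R(-z)^*R(z)=1$. If $R$ is a symplectic power series, the theory $R\cdot\Omega$ on $H'$ is the sum over stable graphs, weighted by the inverse of the number of automorphisms, of the following classes pushed forward from the boundary strata. One places $\Omega$ at each vertex, $R^{-1}(\bar\psi)\alpha_i$ at each leg, and
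\[\frac{\eta-\big(R^{-1}(\bar\psi)\otimes R^{-1}(\bar\psi')\big)\eta'}{\bar\psi+\bar\psi'}\]
at each edge, where $\eta$ and $\eta'$ are dual to the pairings. We have
\[R_1\cdot(R_2\cdot\Omega)=(R_1R_2)\cdot\Omega.\]
This is \cite[Proposition~2.4]{PPZ}; as noted in \cite[Section~4.3]{CCF}, its proof uses no unit or splitting axiom. A block diagonal $R$ acts on a direct sum of theories one summand at a time.

Suppose that $H$ and $H'$ are graded, and give $z$ degree one. An operator is \emph{filtered} if it does not lower degrees, and $\gr$ denotes its degree-preserving part. A theory is \emph{filtered} if $\eta$ has degree at least $\hat c$ and $\Omega_{g,n}$ has degree at least \eqref{e:hom}. Then $\gr\Omega$ consists of the parts of exactly these degrees. If $\Omega$, $R$ and $R^{-1}$ are filtered, counting degrees in the graph sum gives
\begin{equation}\label{e:gr}
\gr(R\cdot\Omega)=\gr R\cdot\gr\Omega.
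\end{equation}

\subsection{Twisted theories and localization}\label{ss:loc}

Let $T=\CC^*$ act on $V$ with weights $\ell_i$, preserving $w$, and let $\lambda$ be the equivariant parameter. We pass to finite covers of $T$ when necessary. The virtual classes are $T$-equivariant, and Propositions~\ref{p:glue} and~\ref{p:S} hold after inverting $\lambda$.

For $\mathbf v\in\op{Hom}(\widehat G,\QQ)$ let $V^{\mathbf v}$ be spanned by the coordinates with $\ell_i+\rho_i\cdot\mathbf v=0$. The fixed locus of $Y$ is the disjoint union of the nonempty stacks $F=[(V^{\mathbf v})^{ss}/G]$. On $F$, the class $\xi$ equals $(\xi\cdot\mathbf v)\lambda$ plus a nilpotent class. Let $N_F$ be the sum of the remaining coordinates, with $T$-weights $\ell_i+\rho_i\cdot\mathbf v$.

The \emph{twisted theory} $\Omega^F$ is that of $(V^{\mathbf v},\Gamma,\chi,w)$, with the virtual classes multiplied by $1/e_T(R\pi_*N_F)$. Its pairing on the sector $g$ is $(\alpha/e_T(N_F^g),\beta)$. Propositions~\ref{p:glue} and~\ref{p:S} hold for it, and define $S^F$ and $A^F_\xi$. After inverting $\lambda$, restriction identifies the equivariant state space with $\bigoplus_F\cH_F[\lambda^{\pm1}]$, and by Lemma~\ref{l:props}(4) it respects pairings. Put $S^{\op{loc}}=\bigoplus S^F$.

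\begin{theorem}\label{t:loc}
In each degree $d$, the operator $R(z):=S(z)S^{\op{loc}}(z)^{-1}$ is a rational function of $z$ which is regular at $z=0$. Its expansion there is symplectic, and
\[\Omega=R\cdot\bigoplus_F\Omega^F.\]
\end{theorem}

\begin{proof}
We apply Lemma~\ref{l:props}(4), as we may by Lemma~\ref{l:chart}. For a fixed quasimap, $T$ acts on $(C,P)$. Call a component \emph{moving} if $T$ acts on it nontrivially. Moving components are bridges. On a maximal connected subcurve with trivial action, $T$ acts on $P$ through a single $\mathbf v$, and this subcurve is a stable quasimap to some $F$.

Cut the curve at a node between such a subcurve and a moving component. By the normalization sequence, the fixed part of the obstruction theory is obtained by gluing along $IF$, so the proof of Proposition~\ref{p:glue} applies to it. The moving part is the sum of the moving parts of the two sides, minus $N_F^g$, plus the smoothing of the node. So the node contributes
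\begin{equation}\label{e:node}
\sum\frac{e_i\otimes e^i}{x-\psi}.
\end{equation}
Here $e_i,e^i$ are dual bases for the twisted pairing, $\psi$ is the cotangent class on the side with trivial action, and $x$ is the tangent class on the moving side. The class $x$ has nonzero weight, so it is invertible.

Let $\br{\ ,\ }^{\op{mov}}$ be the contribution to the two-point function of the fixed chains whose first and last components are moving. Let $x,x'$ be the tangent classes at the two ends. Define a bivector $\Delta(z,z')$, regular at the origin, by
\[(\Delta(z,z'),a\otimes b)=\br{\frac{S^{\op{loc}}(x)^*a}{x-z},\frac{S^{\op{loc}}(x')^*b}{x'-z'}}^{\op{mov}}.\]

First we localize the left side of \eqref{e:unit}. The chains with trivial action give the same expression for the twisted theories. Any other fixed chain consists of a chain with moving ends, with a possibly empty chain with trivial action attached at each end. By \eqref{e:node} and the twisted version of \eqref{e:unit}, the total insertion at the first end is
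\[\frac{\alpha}{z+x}+\sum\br{\frac{\alpha}{z-\psi},\frac{e_i}{x-\psi}}^Fe^i=\frac{S^{\op{loc}}(x)^*S^{\op{loc}}(z)\alpha}{z+x}.\]
Setting $a=S^{\op{loc}}(z)\alpha$ and $b=S^{\op{loc}}(z')\beta$, we obtain
\begin{equation}\label{e:RR}
(R(z)a,R(z')b)=(a,b)+(z+z')\big(\Delta(-z,-z'),a\otimes b\big).
\end{equation}
Letting $z'\to\infty$ gives
\begin{equation}\label{e:leg}
(R(z)a,b)=(a,b)+\br{\frac{S^{\op{loc}}(x)^*a}{x+z},S^{\op{loc}}(x')^*b}^{\op{mov}}.
\end{equation}
So $R$ is rational and regular at $z=0$. By \eqref{e:RR} it is symplectic, and $\Delta$ is the edge term of its action.

Now let $2g-2+n>0$. Call a maximal connected subcurve with trivial action a \emph{vertex} if it is not a chain of bridges. The rest of a fixed curve consists of chains, which join two vertices or join a vertex to a marking. This defines a stable graph, which is locally constant on the fixed locus. By \eqref{e:node} and \eqref{e:anc}, a vertex contributes $\Omega^F$, with the insertion $S^{\op{loc}}(x)e_i/(x-\bar\psi)$ at each node. Summing over the chains between two vertices gives $\Delta(\bar\psi,\bar\psi')$. By \eqref{e:leg}, summing over the possibly empty chains from a vertex to a marking with insertion $b$ gives $R(-\bar\psi)^*b=R^{-1}(\bar\psi)b$. This is the required graph sum.
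\end{proof}

By \eqref{e:ode} we also have
\begin{equation}\label{e:Rode}
z\partial_\xi R=A_\xi R-R\bigoplus_FA^F_\xi.
\end{equation}

\section{The master model}\label{s:master}

From now on $(V,\Gamma,\chi,w)$ is compact and Calabi--Yau, and $\theta,\theta'$ are two phases.

\subsection{Construction}

Let $m\geq\max(2,\dim G)$. Choose $\theta_0,\dots,\theta_m\in\hG$ with
\[\theta_0+\dots+\theta_m=0,\]
such that $\theta_0$ and $\theta_1$ lie in the chambers of $\theta$ and $\theta'$. Let $\wt\Gamma=\Gamma\times\CC^*$, and let $h$ be the projection to the second factor. Let $\wt V=V\oplus\CC^{m+1}$, where the new coordinate $y_a$ has weight $h-\theta_a$. The \emph{master model} is $(\wt V,\wt\Gamma,\chi,w)$. No invariant function involves the $y_a$, so it is compact.

For a general choice, every $\theta_a$ is a phase, and $h$ is a phase of the master model. Indeed, suppose that $h$ lies in a hyperplane spanned by $\dim G$ independent weights. Then the projections of these weights to $\widehat G_\QQ$ are dependent. They consist of some independent $\rho_i$ and at most $m$ of the $-\theta_a$, and any $m$ of the $\theta_a$ can be varied freely. We fix a general choice. After multiplying by a common integer, we may assume that every $\theta_b$ is trivial on all stabilizers in every $Y_{\theta_a}$.

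Let $T$ act on $y_a$ with weight $a$ and trivially on $V$. We write $\wt\cH$, $\wt\Omega$, $\wt S$ and $\wt A_\xi$ for the equivariant theory of the phase $h$, and grade $\wt\cH$ by the same rule as before. We write the K\"ahler parameter as $t+h\log Q$ with $t\in\hG_\CC$. A quasimap of degree $(d,k)$ then has weight $e^{t\cdot d}Q^k$.

\begin{lemma}\label{l:fano}
Each $\wt\Omega_{g,n}$ and each $\wt A_\xi$ is a finite sum over $(d,k)$.
\end{lemma}

\begin{proof}
The sum of the weights of $\wt V$ is $q\chi+(m+1)h$. So by \eqref{e:vdim} the virtual dimension is $(m+1)k$ plus a bounded quantity. Choose a basis of $\wt\cH$ consisting of classes defined without inverting $\lambda$. The degeneracy loci are proper, so for these insertions the invariants are polynomial in $\lambda$. They therefore vanish for large $k$ by dimension. By Lemma~\ref{l:deg}, finitely many degrees remain.
\end{proof}

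Similarly, $\wt S$ is homogeneous of degree zero if $z$ and $\lambda$ have degree one and $Q$ has degree $m+1$.

At a semistable point some $y_a$ is nonzero. So the fixed loci for which $\mathbf v$ vanishes on $\widehat G$ are exactly
\[F_a=\{y_b=0\text{ for }b\neq a\}\cong Y_{\theta_a},\qquad 0\leq a\leq m.\]
We write $\cH_a=\cH_{\theta_a}$. On $F_a$ we have $h=\theta_a-a\lambda$, and the normal bundle has Chern roots
\[\nu_b=\mu_b+\theta_a-\theta_b,\qquad\mu_b:=(b-a)\lambda,\qquad b\neq a.\]
We will need no information about the other fixed loci.

\subsection{The twisted theory of $F_a$}

Put $p(\kappa)=\prod_{b=0}^m(\kappa+b\lambda)$, and introduce variables $\kappa$ and $s$ by
\begin{equation}\label{e:s}
Q=p(\kappa),\qquad s=t+\sum_{b=0}^m\theta_b\log(\kappa+b\lambda)+\tfrac12\chi\log p'(\kappa).
\end{equation}
In this subsection $\kappa$ is the root which tends to $-a\lambda$ as $Q\to0$. We choose any branches of the logarithms with $\log Q=\sum\log(\kappa+b\lambda)$. Put $\mu=\prod_{b\neq a}\mu_b=p'(-a\lambda)$, with the square root determined by the branch of $\log p'$. Let $\varphi$ be the convergent series in $Q$ with no constant term such that
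\begin{equation}\label{e:phi}
Q\partial_Q\varphi=\kappa+a\lambda.
\end{equation}
Define
\[\bar S_a:=e^{-\varphi/z}S^{F_a},\qquad L_a:=\bar S_a\,e^{(t+\theta_a\log Q)/z}.\]
In the next statement $\lambda$ and $Q$ are treated as scalars.

\begin{proposition}\label{p:lead}
\begin{enumerate}
\item The theory $\Omega^{F_a}$ is filtered. The leading term of its pairing is $\mu^{-1}(\ ,\ )$, and $\gr\Omega^{F_a}_{g,n}=\mu^{-n/2}\,\Omega^{\theta_a}_{g,n}(s)$.
\item The operators $A^{F_a}_h-\kappa$ and $A^{F_a}_\xi$, for $\xi\in\hG_\CC$, raise degrees by at least one.
\item The operator $L_a$ is filtered, and $\gr L_a=L^{\theta_a}(s,z)\,e^{\xi_a/z}$ for a constant $\xi_a\in\hG_\CC$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a quasimap to $F_a$, the section $y_a$ vanishes at $j=k-\theta_a\cdot d$ points $x_1,\dots,x_j$, and $L_h=L_{\theta_a}(\sum x_i)$. These points avoid the nodes and markings but may coincide. We order them and divide by $j!$. Let $\fB^{[j]}$ be the smooth stack of tuples $(C,P,x_1,\dots,x_j)$ in which each bridge where $P$ has degree zero carries some $x_i$.

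Suppose first that $2g-2+n>0$ or $d\neq0$. Forgetting the points and contracting the bridges of degree zero gives a proper map $\fB^{[j]}\to\fB^{[0]}$ of Deligne--Mumford type. The contraction does not change $R\pi_*\cV(-\Sigma)$, the evaluations or the cosection. So the cosected morphism for $F_a$ is the base change of that for $\theta_a$. By Lemma~\ref{l:props}(1), its contribution is $[\cQ_{g,n,d}](\alpha)$ capped with the pushforward of the twisting class to $\fB^{[0]}$. This shows that the theory is filtered. The leading term is given by the integral of the twisting class over the fiber $C[j]$ above a smooth curve $C$.

Put $E_b=L_{\theta_a-\theta_b}$, with $T$-weight $\mu_b$, and $l_b=\deg E_b$. This bundle is pulled back from the coarse curve. Adding the points one at a time, we see that the twisting class is $\prod_{b\neq a}e_T(R\pi_*E_b)^{-1}$ times
\[I_j=\prod_{i=1}^j\prod_{b\neq a}\Big(\mu_b+x_i^*c_1(E_b)-x_i^*c_1(\omega_{\log})+\sum_{i'<i}\delta_{ii'}\Big)^{-1}.\]
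Here the Chern classes are non-equivariant, and $\delta_{ii'}$ is the divisor $x_i=x_{i'}$. It satisfies $\delta_{ii'}^2=-x_i^*c_1(\omega_{\log})\delta_{ii'}$.

A monomial in the $\delta_{ii'}$ determines a graph on $\{1,\dots,j\}$. Both its coefficient in $I_j$ and the resulting integral over $C[j]$ are products over the connected components of this graph. Each component contributes a universal linear combination of the $l_b$ and $\deg\omega_{\log}$. Let $b_j(\mu_\bullet)$ be the sum of the constant terms of the coefficients of the spanning trees, and let $\Phi(\mu_\bullet,Q)=\sum_{j\geq1}b_jQ^j/j!$. The exponential formula gives
\begin{equation}\label{e:exp}
\sum_j\frac{Q^j}{j!}\int_{C[j]}I_j=\exp\Big(\sum_{b\neq a}l_b\,\partial_{\mu_b}\Phi+(2g-2+n)\Phi'\Big)
\end{equation}
for another universal series $\Phi'$.

We determine these series from $C=\PP^1$ with no markings, where $\op{Sym}^jC=\PP^j$. Let $y=O(Q)$ solve $y\prod(y+\mu_b)=Q$, so that $y=\kappa+a\lambda$. By Lagrange inversion, the left side of \eqref{e:exp} is
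\[\sum_jQ^j\,[H^j]\prod_{b\neq a}\frac{\mu_b^{l_b+1}}{(H+\mu_b)^{l_b+j+1}}=\frac{\mu}{p'(\kappa)}\prod_{b\neq a}\Big(\frac{\mu_b}{y+\mu_b}\Big)^{l_b}.\]
Hence $\Phi'=\frac12\log(p'(\kappa)/\mu)$ and $\partial_{\mu_b}\Phi=\log(\mu_b/(y+\mu_b))$. These identities hold for independent variables $\mu_b$. The total coefficient of $[\cQ_{g,n,d}](\alpha)$ in the leading term is therefore
\[e^{t\cdot d}Q^{\theta_a\cdot d}\Big(\frac{p'(\kappa)}{\mu}\Big)^{g-1+n/2}\prod_{b\neq a}\frac{\mu_b^{g-1}}{(\kappa+b\lambda)^{l_b}}=\mu^{-n/2}e^{s\cdot d}.\]
This proves (1).

Next, $\partial_{\mu_b}(Q\partial_Q\Phi)=-Q\partial_Qy/(y+\mu_b)=\partial_{\mu_b}y$. The coefficients of $Q^j$ in $Q\partial_Q\Phi$ and in $y$ are homogeneous in the $\mu_b$, of the same nonzero degree $1-j(m+1)$. So $Q\partial_Q\Phi=y$, that is, $\Phi=\varphi$.

It remains to treat $(g,n,d)=(0,2,0)$. Forget all points except $x_1$. What remains is the stack $IY$ of constant quasimaps, which gives the twisted pairing. The fiber is the Losev--Manin space of dimension $j-1$. Since $\omega_{\log}$ is trivial, only spanning trees contribute. So the corresponding operator is multiplication by $\Phi(\nu_\bullet,Q)$. This equals $\varphi+\beta$ plus terms of degree at least two, where
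\[\beta=\sum_{b\neq a}(\theta_a-\theta_b)\log\frac{\mu_b}{\kappa+b\lambda}.\]
The two-point operators with $d\neq0$ raise degrees by at least one. This proves (2).

Modulo $\chi$, we have $t+\theta_a\log Q+\beta=s+\xi_a$ with $\xi_a$ constant. So the part of degree one of $A^{F_a}_h-\kappa$ is $A^{\theta_a}_{Q\partial_Qs}(s)$. By \eqref{e:ode} and \eqref{e:phi},
\[zQ\partial_Q\bar S_a=(A^{F_a}_h-\kappa)\bar S_a-\bar S_a\theta_a.\]
This equation determines $\bar S_a$ recursively from its value $1$ at $Q=0$, and the recursion shows that $\bar S_a$ is filtered. The leading part of the equation is solved by $S^{\theta_a}(s,z)e^{\beta/z}$. This proves (3).
\end{proof}

\subsection{The shift operator}

\begin{proposition}\label{p:shift}
There is an operator $\mathbb S$ on $\bigoplus_F\cH_F$, which is a finite sum of monomials $e^{t\cdot d}Q^k$ with coefficients in $\CC[z,\lambda^{\pm1},(\lambda+z)^{-1}]$, such that
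\[\mathbb S\,\wt S(z,\lambda+z)=\wt S(z,\lambda)\bigoplus_F\mathsf D_F.\]
Here $\mathsf D_F$ is an operator on $\cH_F$, and $\mathsf D_{F_a}$ is $Q^a$ times a product of factors $(\nu_b+iz)^{\pm1}$ with $i\in\ZZ$.
\end{proposition}

\begin{proof}
Add two more coordinates $v_0,v_1$, and one more gauge factor $\CC^*$ with character $h'$. Let it act with weight $1$ on $v_0,v_1$ and with weight $-a$ on $y_a$. This GLSM is compact. For $n'\gg0$, the phase $h+n'h'$ has semistable locus $\wt V^{ss}\times(\CC^2\setminus0)$. Its quotient is a bundle over $\PP^1$ whose fiber is the quotient of the master model.

Let $T$ act as before, and let a second torus, with parameter $z$, scale $v_1$. The resulting two-dimensional torus acts on the fibers over $0$ and $\infty$ through $T$, with parameters $\lambda$ and $\lambda+z$. Let $\iota_0,\iota_\infty$ be the inclusions of these fibers. Define $\mathbb S$ by
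\[(\alpha,\mathbb S\beta)=\br{\iota_{0*}\alpha,\iota_{\infty*}\beta},\]
where we sum only over quasimaps with $\deg L_{h'}=1$. The proof of Lemma~\ref{l:fano} shows that this sum is finite, with coefficients as stated.

Now localize. A contributing chain maps its markings to $0$ and $\infty$. So one component maps isomorphically to $\PP^1$ on coarse spaces. The torus $T$ acts trivially on this component, so it lies in the subbundle with fiber $F$, for a single $F$. The other components form two possibly empty $T$-fixed chains in the two fibers. They are attached at nodes with smoothing classes $z-\psi$ and $-z-\psi$. Summing over these chains replaces $\alpha$ by $\wt S(z,\lambda)^*\alpha$, and $\beta$ by
\[\wt S(-z,\lambda+z)^*\beta=\wt S(z,\lambda+z)^{-1}\beta.\]
Let $\mathsf D_F$ be the contribution of the middle component. This proves the identity.

For $F=F_a$ the subbundle is $Y_{\theta_a}\times\PP^1$. The middle component is invariant under rotation and has no base points at its ends. So it is a constant section, of degree $(0,a)$. These sections form the stack $IY_{\theta_a}$, which contributes the pairing. The deformations along $\PP^1$ cancel the Euler classes coming from $\iota_{0*}$ and $\iota_{\infty*}$. Each $y_b$ contributes the inverse Euler class of the cohomology of a line bundle on $\PP^1$ whose class at $0$ is $\nu_b$. This has the stated form.
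\end{proof}

\section{The correspondence between phases}\label{s:main}

Set $\lambda=1$. Let $\cP$ be the product of $\hG_\CC$ and the universal cover of $\{\kappa: p(\kappa)p'(\kappa)\neq0\}$. By \eqref{e:s}, both $(t,\kappa)$ and $(s,\kappa)$ are global coordinates on $\cP$, and $(t,\log Q)$ are local coordinates. By Lemma~\ref{l:fano} and Proposition~\ref{p:shift}, the objects $\wt\Omega$, $\wt A_\xi$ and $\mathbb S$ are holomorphic on $\cP$.

We say \emph{near the cusp $a$} to mean that $t$ lies in a given compact set and $\kappa$ is sufficiently close to $-a$, on a chosen sheet. From now on, each coefficient of $Q^k$ in $\wt S$ is expanded at $z=0$. A series in $z$ is called holomorphic on an open set if all its coefficients are.

Let $R$ be the operator of Theorem~\ref{t:loc} for the master model, and let $R_a$ be its restriction to $\cH_a$. Put
\begin{equation}\label{e:Psi}
\Psi_a:=R_aL_a=e^{-\varphi/z}\,\wt S|_{\cH_a}\,e^{(t+\theta_a\log Q)/z}.
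\end{equation}
By \eqref{e:ode} and \eqref{e:phi}, its columns are flat for the connection
\[\nabla_\xi=\partial_\xi-z^{-1}\big(\wt A_\xi-\kappa\,\partial_\xi\log Q\big)\]
on $\cP$, which does not depend on $a$. Moreover $(\Psi_a(-z)\alpha,\Psi_a(z)\beta)$ is the twisted pairing of $\alpha$ and $\beta$.

The operators $\bar S_a^{\pm1}$ and $L_a^{\pm1}$ are filtered and have the form $1+O(z^{-1})$. So they are polynomials in $z^{-1}$, of degree at most some $\ell$.

\subsection{Convergence at the cusps}

\begin{lemma}\label{l:conv}
The series $\Psi_a$, $R_a$ and $L_a$ converge near the cusp $a$, on a domain which is independent of the power of $z$. Each coefficient of $R_a$ and $L_a$ is a rational function of $t$, $\log Q$ and finitely many coefficients of $\Psi_a$.
\end{lemma}

\begin{proof}
Write $\wt S=\sum Q^k\wt S_k$ with $k\in\frac1M\ZZ_{\geq0}$, and $\wt A_h=h+\sum_{i>0}Q^iA_{(i)}$. The second sum is finite. By \eqref{e:ode},
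\[(kz-\op{ad}h)\wt S_k=\sum_iA_{(i)}\wt S_{k-i}.\]
Choose $c>0$ such that the nonzero eigenvalues of $\op{ad}h$ have modulus at least $2c$. Fix $k>0$. For $0<k'\leq k$, the coefficient $\wt S_{k'}$ has no pole in $0<|z|\leq c/k$. On the circle $|z|=c/k$ we have
\[\|(k'z-\op{ad}h)^{-1}\|\leq C_0(k/k')^{n_0}\]
for constants $C_0$ and $n_0$. On this circle, therefore,
\[\|\wt S_{k'}\|\leq\prod_{i=1}^{Mk}C_1(Mk/i)^{n_0}\leq C_2^k,\]
uniformly for $t$ in a compact set. By Cauchy's estimate, the coefficient of $Q^{k'}$ in $e^{-\varphi/z}$ satisfies a bound of the same kind. So the coefficient of $Q^kz^i$ in $\Psi^\circ:=e^{-\varphi/z}\wt S|_{\cH_a}$ is at most $C_3^k(k/c)^i$. Every coefficient of $\Psi^\circ$ in $z$ thus converges for $|Q|<1/C_3$.

Write $\bar S_a^{-1}=1+\sum_{i=1}^\ell X_iz^{-i}$. The product $\Psi^\circ\bar S_a^{-1}=R_a$ has no pole. The vanishing of the $\cH_a$-components of its coefficients of $z^{-1},\dots,z^{-\ell}$ is a square linear system for the $X_i$. Its matrix is the identity at $Q=0$. Both claims now follow from Cramer's rule.
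\end{proof}

\subsection{The summand attached to a root}

Let $\Pi_a$ be the projection of $\wt\cH=\bigoplus\cH_F$ onto $\cH_a$.

\begin{proposition}\label{p:block}
Outside a proper analytic subset of $\cP$, there exist holomorphic families of
\begin{itemize}
\item $\nabla$-horizontal projectors $P(z)=P_0+P_1z+\cdots$ on $\wt\cH[[z]]$;
\item symplectic series $\widehat R(z)=1+O(z)$ with $P=\widehat RP_0\widehat R^{-1}$;
\item theories $\Xi$ on the image of $P_0$;
\end{itemize}
such that near every cusp $a$ we have $P=R\Pi_aR^{-1}$ and
\begin{equation}\label{e:Xi}
\Xi=(\widehat R^{-1}R_a)\cdot\Omega^{F_a}.
\end{equation}
The coefficients $P_i$ are meromorphic on $\cP$.
\end{proposition}

\begin{proof}
Choose $\xi\in h+\hG_\QQ$ which takes distinct values on the vectors $\mathbf v$ of the distinct fixed loci. By \eqref{e:Rode}, $R(0)$ conjugates $\bigoplus A^F_\xi$ to $\wt A_\xi$. By Proposition~\ref{p:lead}(2), the only eigenvalue of $A^{F_a}_\xi$ is $\kappa$. It differs from the eigenvalues of the other blocks, as one sees at $Q=0$.

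So near the cusp $a$, the function $\kappa$ is an eigenvalue of $\wt A_\xi$ of multiplicity exactly $\dim\cH_a$. Since $\cP$ is connected, this holds outside a proper analytic subset, and $\dim\cH_a$ is independent of $a$. Let $P_0$ be the spectral projector of this eigenvalue.

The formal series $R\Pi_aR^{-1}$ has constant term $P_0$, and it satisfies
\[P^2=P,\qquad z\partial_\xi P=[\wt A_\xi,P].\]
These equations determine $P_i$ from the previous coefficients. The first gives its diagonal blocks with respect to $P_0$. The second gives its off-diagonal blocks, on which $\op{ad}\wt A_\xi$ is invertible. This recursion does not involve $a$. It defines meromorphic functions on $\cP$, which are holomorphic wherever $\kappa$ has the generic multiplicity. It is also regular at $Q=0$, so these functions have the expansion $R\Pi_aR^{-1}$ at each cusp. By the identity theorem, $P$ is a horizontal projector and $P(-z)^*=P(z)$.

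Define
\[\widehat R=\big(PP_0+(1-P)(1-P_0)\big)\big(1-(P-P_0)^2\big)^{-1/2}.\]
This is a power series, since $P-P_0=O(z)$. It is symplectic and conjugates $P_0$ to $P$. Let $\Xi$ be the restriction of $\widehat R^{-1}\cdot\wt\Omega$ to the image of $P_0$.

Near the cusp $a$, Theorem~\ref{t:loc} gives $\widehat R^{-1}\cdot\wt\Omega=(\widehat R^{-1}R)\cdot\bigoplus\Omega^F$. The series $\widehat R^{-1}R$ maps $\cH_a$ to the image of $P_0$, and the other summands to its kernel. This proves \eqref{e:Xi}.
\end{proof}

Let $\mathcal U_\theta\subset\hG_\CC$ be the interior of the set on which $S^\theta$ and all $\Omega^\theta_{g,n}$ converge absolutely. It is convex.

\begin{proposition}\label{p:conv}
The set $\mathcal U_{\theta_a}$ contains the values of $s$ near the cusp $a$. In particular $\mathcal U_\theta$ is nonempty for every phase.
\end{proposition}

\begin{proof}
By \eqref{e:Xi} and Lemma~\ref{l:conv}, all $\Omega^{F_a}_{g,n}$ converge on a common domain near the cusp. So do their leading terms $\Omega^{\theta_a}_{g,n}(s)$, as Laurent series in $Q^{1/M}$. By \eqref{e:s}, the function $s-t-\theta_a\log Q$ is holomorphic at $Q=0$, so we may absorb it into $t$. Thus
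\[\sum_de^{t\cdot d}Q^{\theta_a\cdot d}\,\Omega_{g,n,d}\]
converges as a series in $Q$, uniformly for $t$ in a compact set and $|Q|=\epsilon_0$. Here $\epsilon_0$ is independent of $g$ and $n$.

The series is periodic in the imaginary part of $t$. Taking Fourier coefficients gives $\|\Omega_{g,n,d}\|\leq C_{g,n}\epsilon_0^{-\theta_a\cdot d}$. By Lemma~\ref{l:deg}, the series then converges absolutely for $t$ in any compact set and $|Q|$ small, independently of $g$ and $n$. The same argument applies to $S^{\theta_a}$, by Proposition~\ref{p:lead}(3).
\end{proof}

\subsection{Analytic continuation}

The equation $\nabla\Psi_a=0$ is an infinite system for the coefficients of $\Psi_a$, and it is not triangular. So continuation requires an argument.

\begin{lemma}\label{l:cont}
There is a proper analytic subset $\mathcal Z\subset\cP$ such that $\Psi_a$ continues along every path in $\cP\setminus\mathcal Z$, as a flat frame of $P\big(\wt\cH((z))\big)$.
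\end{lemma}

\begin{proof}
Let $\mathbb F$ be the field of meromorphic functions on $\cP$, and let $\cE=P\big(\wt\cH\otimes\mathbb F[[z]]\big)$. Near the cusp $a$, this module has the frame $R_a=\Psi_aL_a^{-1}$. Since $\Psi_a$ is flat and $L_a^{\pm1}$ has a pole of order at most $\ell$, all iterated covariant derivatives of elements of $\cE$ lie in $z^{-2\ell}\cE$. So these derivatives generate a $\nabla$-stable free $\mathbb F[[z]]$-module $\cE'$ of rank $\dim\cH_a$.

By Nakayama's lemma, $\cE'$ has a basis consisting of iterated derivatives of columns of $P$. Choose a nonzero maximal minor of this basis. Let $\mathcal Z$ be the union of the subset in Proposition~\ref{p:block} and the zeros of the leading coefficient of this minor. In the chosen basis, the connection matrix is a power series in $z$, and it is holomorphic on $\cP\setminus\mathcal Z$. Modulo any power of $z$ we now have a finite linear system. Its solutions continue along all paths, and frames remain frames.
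\end{proof}

Choose a path in $\cP\setminus\mathcal Z$ from the cusp $a$ to the cusp $b$. At its end we have two flat frames, so
\begin{equation}\label{e:U}
\Psi_a=\Psi_b\,U
\end{equation}
for a constant isomorphism $U\colon\cH_a((z))\to\cH_b((z))$. It is symplectic for the twisted pairings.

\begin{proposition}\label{p:filt}
The operators $U$ and $U^{-1}$ are filtered.
\end{proposition}

\begin{proof}
Write $U=\sum_{k\geq k_0}U_k$, where $U_k$ raises degrees by $k\in\QQ$ and $U_{k_0}\neq0$.

Restore $\lambda$ by homogeneity. In \eqref{e:Psi} this replaces $\log Q$ by $\log(Q/\lambda^{m+1})$, and $U$ becomes $\sum\lambda^{-k}U_k$. Write $X^+$ for the Taylor expansion of $X$ at $\lambda=1+z$, with $t$ and $Q$ fixed. This operation commutes with analytic continuation. Proposition~\ref{p:shift} gives
\[\mathbb S\,\Psi_a^+=\Psi_aD_a,\qquad D_a=e^{(\varphi-\varphi^+)/z}\,\mathsf D_{F_a}\,(1+z)^{-(m+1)\theta_a/z}.\]
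The function $\varphi$ continues along the path by \eqref{e:phi}, so the identity persists. At every point of the path,
\[D_a=C_a(1+c_az+N_a+\cdots).\]
Here $C_a\neq0$ and $c_a$ are scalars, $N_a$ is multiplication by a divisor class, and the omitted terms raise degrees by at least two.

Compare this with the identity for $b$ at the endpoint. By \eqref{e:U},
\begin{equation}\label{e:diff}
D_b\,U^+=U\,D_a,\qquad U^+=\sum(1+z)^{-k}U_k.
\end{equation}
The part of degree $k_0$ gives $C_a=C_b$. The part of degree $k_0+1$ then gives
\[(c_b-c_a-k_0)\,zU_{k_0}=U_{k_0}N_a-N_bU_{k_0}.\]
The map $X\mapsto XN_a-N_bX$ is nilpotent, so $k_0=c_b-c_a$.

Equation~\eqref{e:diff} can also be written as $D_a(U^{-1})^+=U^{-1}D_b$. By the same argument, the lowest degree in $U^{-1}$ is $c_a-c_b=-k_0$. On the other hand $U^{-1}(z)=U(-z)^*$. Each twisted pairing differs by a filtered automorphism from a homogeneous pairing, and both homogeneous pairings have degree $\hat c$. So the lowest degree in $U^{-1}$ is also $k_0$. Hence $k_0=0$.
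\end{proof}

\subsection{The all-genus correspondence}

\begin{theorem}\label{t:main}
Let $\theta,\theta'$ be phases of a compact Calabi--Yau abelian GLSM, and let $\gamma$ be a path in $\hG_\CC$ from $\mathcal U_\theta$ to $\mathcal U_{\theta'}$. After an arbitrarily small perturbation of $\gamma$, the functions $L^\theta$ and $\Omega^\theta_{g,n}$ all continue analytically along $\gamma$. There is a constant, degree-preserving, symplectic isomorphism
\[\UU\colon\cH_\theta[z^{\pm1}]\to\cH_{\theta'}[z^{\pm1}]\]
such that near the end of $\gamma$ the operator $\Theta:=L^{\theta'}\circ\UU\circ(L^\theta)^{-1}$ has the following properties:
\begin{itemize}
\item $\Theta$ and $\Theta^{-1}$ are polynomial in $z$;
\item $\Theta$ is a gauge equivalence from $QDM(\theta)$ to $QDM(\theta')$ which preserves the pairing;
\item $\Omega^{\theta'}_{g,n}=(\Theta\cdot\Omega^\theta)_{g,n}$ whenever $2g-2+n>0$.
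\end{itemize}
\end{theorem}

\begin{proof}
The phases $\theta$ and $\theta'$ have the same theories as $\theta_0$ and $\theta_1$. By Proposition~\ref{p:conv}, we can prolong $\gamma$ inside the convex sets $\mathcal U_\theta$ and $\mathcal U_{\theta'}$, so that its ends are values of $s$ near the cusps $0$ and $1$. Since $(s,\kappa)$ are global coordinates, the prolonged path lifts to a path in $\cP$ between these cusps. Perturb the lift so that it avoids $\mathcal Z$.

Then $\Psi_0$ continues along the lift. By Lemma~\ref{l:conv}, $R_0$ and $L_0$ continue meromorphically, with poles only at the zeros of a single determinant. After a further perturbation they are holomorphic along the path. By \eqref{e:Xi}, the formula
\[\Omega^{F_0}=(\widehat R^{-1}R_0)^{-1}\cdot\Xi\]
now continues $\Omega^{F_0}$; the inverse here is an adjoint, so it is holomorphic. The continuations of $L_0$ and $\Omega^{F_0}$ remain filtered, and their leading terms remain locally functions of $s$ alone. By Proposition~\ref{p:lead}, these leading terms continue $L^\theta$ and $\Omega^\theta$ along the projected path.

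At the cusp $1$, apply \eqref{e:Xi} once more. We get
\[\Omega^{F_1}=\mathsf R\cdot\Omega^{F_0},\qquad\mathsf R:=(\widehat R^{-1}R_1)^{-1}(\widehat R^{-1}R_0).\]
Here $\mathsf R$ is a symplectic power series in $z$ with $R_0=R_1\mathsf R$. By \eqref{e:Psi} and \eqref{e:U},
\[\mathsf R=L_1\,U\,L_0^{-1}.\]
By Proposition~\ref{p:filt}, $\mathsf R$ and $\mathsf R^{-1}$ are filtered. So \eqref{e:gr} gives
\[\gr\Omega^{F_1}=\gr\mathsf R\cdot\gr\Omega^{F_0},\qquad\gr\mathsf R=\gr L_1\circ\gr U\circ(\gr L_0)^{-1}.\]
The operators $(\gr\mathsf R)^{\pm1}$ are homogeneous power series, and hence polynomials.

Let $\mu^{(0)}$ and $\mu^{(1)}$ be the constants $\mu$ at the two cusps, and put
\[\UU:=\big(\mu^{(0)}\big)^{1/2}\big(\mu^{(1)}\big)^{-1/2}\,e^{\xi_1/z}\circ\gr U\circ e^{-\xi_0/z}.\]
By Proposition~\ref{p:lead}, $\UU$ is symplectic for the untwisted pairings, $\Theta$ is a scalar multiple of $\gr\mathsf R$, and the identity above becomes $\Omega^{\theta'}=\Theta\cdot\Omega^\theta$. Since $\Theta$ takes one fundamental solution to another, it is a gauge equivalence. Finally, these identities continue back to the original end of $\gamma$, because the prolongation lies in $\mathcal U_{\theta'}$.
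\end{proof}

\begin{remark}
Two gauge equivalences along the same path differ by an automorphism of the quantum $D$-module. For hypersurfaces, the genus zero equivalences of \cite{CIR, Sh} are induced by Orlov's functor. We expect that for suitable paths $\UU$ is likewise induced, up to sign, by a window equivalence between categories of factorizations. The argument above does not show this.
\end{remark}

\section{Appendix}

Here we construct the pullback used in Section~\ref{s:inv}. We use Borel--Moore homology of Artin stacks (see for instance \cite{Kh}) and of their closed semialgebraic subsets. It has smooth pullbacks, long exact sequences for closed subsets, and pushforwards along proper maps of Deligne--Mumford type. All stacks may be replaced by open substacks of finite type.

\subsection{Cosected morphisms}

Let $f\colon\cM\to B$ be a morphism from a Deligne--Mumford stack to a smooth Artin stack. Let $W$ be a function on $B$ with $f^*W=0$. Let $\tau\colon\fD\to\mathbb A^1$ be the deformation to the normal cone \cite{BF, Kr}. Its general fiber is $B$ and its special fiber is the cone stack $\fC$ of $f$. The function $W/\tau$ is regular on $\fD$. We call its restriction to $\fC$ the \emph{normal derivative} of $W$.

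\begin{definition}
The morphism $f$ is \emph{cosected} if it is equipped with a perfect obstruction theory $\fC\subset\fE$, and with a linear function $\sigma$ on the vector bundle stack $\fE$ which extends the normal derivative of $W$. The \emph{degeneracy locus} $Z\subset\cM$ is the set of points over which $\sigma$ vanishes identically.
\end{definition}

Over $\cM\setminus Z$, the set $\{\re\sigma\leq0\}$ is a bundle of closed half-spaces, so it has no Borel--Moore homology. Therefore
\begin{equation}\label{e:dimred}
H^{BM}_*(Z)\cong H^{BM}_*(\fE|_Z)\xrightarrow{\sim}\bH(\fE,\sigma),
\end{equation}
up to a shift of degree.

Let $\alpha\in\bH(B,W)$. Consider the closed subset of $\fD$ on which $\tau\in[0,\infty)$ and $\re(W/\tau)\leq0$. Its part over $\tau>0$ carries the class $(0,\infty)\times\alpha$. The boundary map, normalized to be the identity for a trivial family, sends this class to $\bH(\fC,\sigma)$. Push the result forward to $\fE$ and apply the inverse of \eqref{e:dimred}. This defines
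\[f^!\colon\bH(B,W)\to H^{BM}_*(Z).\]

\begin{lemma}\label{l:props}
\begin{enumerate}
\item The map $f^!$ commutes with cap product by $H^*(B)$. Let $B'$ be smooth, let $g\colon B'\to B$ be proper of Deligne--Mumford type, and let $f'$ be the base change of $f$. Then $f^!g_*=g_*f'^!$.
\item Let $g\colon B\to B_0$ be smooth and representable, with $W$ pulled back from $B_0$. Then $gf$ is cosected, with vector bundle stack $[\fE/T_{B/B_0}]$, and $(gf)^!=f^!g^*$.
\item We have $(f_1\times f_2)^!(\alpha_1\times\alpha_2)=f_1^!\alpha_1\times f_2^!\alpha_2$.
\item Let a torus $T$ act on all the data, preserving $W$ and $\sigma$. Suppose that $\cM$ is the zero locus of an invariant section of a vector bundle $E$ on a Deligne--Mumford stack $X$ which is smooth and representable over $B$, and that $\fE=[E/T_{X/B}]$. Let $\iota\colon\cM^T\to\cM$ be the fixed locus, and let $f_T\colon\cM^T\to X^T$ be cosected by the fixed part of $E$. Then, after localization,
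\[f^!\alpha=\iota_*\big(f_T^!(\alpha|_{X^T})/e_T(N^{\op{vir}})\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Boundary maps commute with cap products, proper pushforwards and smooth pullbacks. In (1), the induced map of deformation spaces is proper, since $\fD'$ is closed in $\fD\times_BB'$. In (2) it is smooth, and $\fC$ is the pullback to $\fE$ of the cone of $gf$. This proves both statements.

For (3), the deformation space of the product is the locus $\tau_1=\tau_2$ in $\fD_1\times\fD_2$. Consider the product of $\alpha_1\times\alpha_2$ with the open sector $0<\tau_1<\tau_2$. The boundary of its boundary is zero. So specialization along the diagonal equals specialization in $\tau_1$ followed by specialization in $\tau_2$. The isomorphism \eqref{e:dimred} is a pushforward, so it also respects products.

For (4) we follow \cite{GP}. By (2) we may assume $B=X$. The localization formula for a smooth Deligne--Mumford stack \cite{Kr, AKLPR} says that $[X]$ is the pushforward of $[X^T]/e_T(N_{X^T/X})$. Cap this with $\alpha$, and apply (1) to $X^T\to X$, whose base change is $\cM^T$. The normal cone of $\cM^T$ in $X^T$ lies in the fixed part of $E$, and $\sigma$ vanishes on the moving part. So the moving part contributes its Euler class.
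\end{proof}

\begin{remark}\label{r:KL}
If $W=0$, then $f^![B]$ is the homology class of the Kiem--Li cycle \cite{KL1}. Both are obtained from $[\fC]$ by operations which commute with proper pushforward. They agree on cycles lying over $Z$. For other cycles we may blow up, so that $\sigma$ maps onto the ideal of a Cartier divisor $D$. Both operations are then intersection with the zero section of $\ker\sigma$, followed by intersection with $-D$.
\end{remark}

\subsection{Charts}

\begin{lemma}\label{l:chart}
Let a torus act diagonally on $V$ and preserve $w$. Then $\cQ_{g,n,d}\to B$ has a presentation as in Lemma~\ref{l:props}(4).
\end{lemma}

\begin{proof}
We work over an open substack of $\fB_{g,n}$ of finite type which contains the image of $\cQ_{g,n,d}$, and on which $L_\theta\otimes\omega_{\log}^{k}$ is relatively ample for large $k$. Since $P$ is representable, a finite sum of bundles $L_\xi$ is a generating sheaf. So there is an equivariant exact sequence of vector bundles
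\[0\to\cV\to\mathcal A\to\mathcal A'\to0\]
on the universal curve, with $R^1\pi_*\mathcal A(-\Sigma)=0$.

Let $A\subset\pi_*\mathcal A$ be the subbundle of sections whose restriction to $\Sigma$ lies in $\cV|_\Sigma$. It surjects onto $\pi_*(\cV|_\Sigma)$ and maps to $E=\pi_*\mathcal A'(-\Sigma)$. The zero locus of this map in the total space of $A$ is the stack of sections of $\cV$, with the required obstruction theory. Let $X$ be the open substack of the total space on which the values on $\Sigma$ are semistable and the stabilizers are finite. Remove from it the points of the zero locus which are not stable quasimaps.
\end{proof}

\end{document}
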